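# Near-parabolic renormalization uniformly in p/q, and Douady's conjecture for rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapiamba obtained bounds for near-parabolic renormalization at every rational $p/q$, with constants depending on the degree and on the length of the continued fraction of $p/q$. He asked whether they can be made independent of $p/q$. For covering maps we prove that they can be made independent of both $p/q$ and the degree, which may be infinite. The underlying estimate holds for any finite number of singular values. It implies that every Siegel disk of a rational map has a Brjuno rotation number, as conjectured by Douady. It also gives the bound on polynomial Siegel disks conjectured by Buff and Chéritat.

## 1. Introduction

### Notation

Write $e(w)=e^{2\pi iw}$, $\mathbb H_y=\{\operatorname{Im}w>y\}$, $\mathbb H=\mathbb H_0$ and $\mathbb D_t=\{|z|<t\}$. For a reduced fraction $p/q$, choose integers with $p'q-pq'=1$ and $0\le q'<q$. We study maps with $f(0)=0$ and $f'(0)=e(\theta)$, where
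$$\theta=\mu_{p/q}(\alpha)=\frac{p+p'\alpha}{q+q'\alpha},\qquad \alpha\in\mathbb C,\quad |\alpha|<10^{-4}.$$
This is the parameter $\mu^+_{p/q}$ of [K]; the other sign follows by complex conjugation. With $\ell=q+q'\alpha$ we have
$$q\theta-p=\alpha/\ell,\qquad q'\theta-p'=-1/\ell.\tag{1}$$

We consider two kinds of maps.

* $\mathcal M_k$ is the class of non-injective holomorphic maps $f:\Omega\to\mathbb C$, on a simply connected domain $0\in\Omega\subset\mathbb C$, that are coverings over the complement of a set $S$ consisting of $0$, $\infty$ and at most $k$ other points. No bound on degrees is assumed.
* A *finite type map* is a non-injective open holomorphic map from an open subset of $\hat{\mathbb C}$ to $\hat{\mathbb C}$, without removable isolated singularities, that is a covering over the complement of a finite set $S$. Rational maps of degree at least two are examples, as are transcendental meromorphic functions with finitely many singular values.

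In both cases the singular values of $f^m$ lie in $S_m=\bigcup_{j<m}f^j(S)$.

The model maps are those of [C]. Put
$$B_d(z)=\Big(\frac{z+a}{1+az}\Big)^d,\quad a=\frac{d-1}{d+1},\qquad B_\infty(z)=\exp\Big(2\,\frac{z-1}{z+1}\Big).$$
Each is a self-map of $\mathbb D$ with the single singular value $0$, and has a triple fixed point at $1$. Let $\Phi_d:\mathbb D\to\mathbb C$ be the attracting Fatou coordinate with $\Phi_d(0)=0$. Composing it with the repelling Fatou parametrization $\mathbb H\to\mathbb D$ that sends $\mathbb R$ to the unit circle gives the horn map $H_d:\mathbb H\to\mathbb C$. Define $F_d:\mathbb D\to\mathbb C$ by $F_d\circ e=e\circ H_d$, normalized by $F_d'(0)>0$. Since $B_d\to B_\infty$ on $\mathbb D$ and near $1$, continuity of Fatou coordinates gives $F_d\to F_\infty$. Let
$$\mathcal F^d_\epsilon=\{F_d\circ\varphi^{-1}:\ \varphi:\mathbb D_{1-\epsilon}\to\mathbb C\text{ univalent},\ \varphi(0)=0\}.$$
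For finite $d$ these are the classes of [C, K], with the multiplier left free. The class $\mathcal M_1$ contains every $\mathcal F^d_0$, the unicritical polynomials fixing $0$, and the maps $\lambda(e^z-1)$.

### Previous results

Invariant classes for near-parabolic renormalization at $p/q=0$ were constructed by Inou and Shishikura [IS] for $d=2$, by Yang [Ya] for $d=3$, and by Chéritat [C] for every finite $d$. Kapiamba [K, Theorem 3.8 and Corollary 4.5] treated all $p/q$. His admissible range of $\alpha$ depends on $d<\infty$ and on the length of the continued fraction of $p/q$.

For real $\theta$, Dudko and Lyubich [DL] proved a priori bounds for all neutral quadratic polynomials; see also [DLL]. Dudko, Luo and Zhang [DLZ] extended them to polynomials of Zakeri type of a fixed degree.

Douady [D] conjectured that Siegel disks of rational maps have Brjuno rotation numbers. Yoccoz [Y] proved this for quadratic polynomials. It was recently proved for all polynomials in [DLZ], using a reduction of Buff, Chéritat and Roesch [BCR]. The rational case is stated as a conjecture in [DLZ].

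### New results

We describe $f^q$ in the coordinate obtained by gluing a sector by $f^{q'}$, as in Yoccoz's sector renormalization [Y]. Let $\Sigma=\{|\operatorname{Re}w|<2,\ \operatorname{Im}w>0\}$.

**Definition.** A *chart* at $p/q$ is a pair of holomorphic maps
$$\Psi:\Sigma\to\operatorname{Dom}(f^q)\setminus\{0\},\qquad G=\mathrm{id}+u:\mathbb H\to\mathbb C,$$
where $u(w)=\alpha+\sum_{l\ge1}u_l\,e(lw)$ and $|u|\le10^{-3}$, such that the maps $\Psi_j=f^j\circ\Psi$ satisfy:

* **(a)** $\Psi_{q'}(w+1)=\Psi(w)$ and $\Psi_q(w)=\Psi(G(w))$, whenever the arguments lie in $\Sigma$.
* **(b)** $\Psi(w)\sim c\,e(w/\ell)$ as $\operatorname{Im}w\to\infty$, for some $c\ne0$.
* **(c)** If $\Psi_j(w)=\Psi_{j'}(w')$ with $0\le j,j'<q$ and $|\operatorname{Re}(w-w')|\le3/4$, then $(j,w)=(j',w')$.

We call $|c|$ the *size* of the chart. We denote by $g$ the map with $g\circ e=e\circ G$.

**Theorem A.** *For every $k$ there are $r,\delta>0$ such that, for every $f\in\mathcal M_k$ and every $p/q$ with $|\alpha|<r$, there is a chart with*
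$$\max_{1\le l\le k}|u_l|\ge\delta .$$
*The same holds for a finite type map $f$ with $\theta\in\mathbb R\setminus\mathbb Q$, where now $k=|S|$ and $r,\delta$ depend on $f$.*

**Theorem B.** *For every $\epsilon\in(0,1)$ and $\vartheta<\pi/2$ there is $r>0$, depending on nothing else, with the following property. Let $f\in\mathcal M_1$ with $S=\{0,v,\infty\}$, let $p/q$ be any rational, and suppose that $0<|\alpha|<r$ and $|\arg\alpha|\le\vartheta$.*

*Then the near-parabolic renormalization $\mathcal R_{p/q}f$ is defined, and the orbit of $v$ enters the attracting petal. When the Fatou coordinate is normalized to take integer values on this orbit, $\mathcal R_{p/q}f$ extends to a map in $\mathcal F^d_\epsilon$. Here $d\in\{2,\dots,\infty\}$ is the order of a branch point of $f$ over $v$.*

For irrational $\theta$ with convergents $p_n/q_n$, let $\mathcal B(\theta)=\sum_n q_n^{-1}\log q_{n+1}$. Write $\operatorname{rad}$ for the conformal radius at $0$. Let $\rho(f)$ be the radius of the largest disk centered at $0$ on which $f$ is defined and injective.

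**Theorem C.** *Suppose that $f$ has a Siegel disk $Z$ at $0$ with rotation number $\theta$.*

1. *If $f$ is a finite type map, then $\mathcal B(\theta)<\infty$.*
2. *If $f\in\mathcal M_k$, then $\log\operatorname{rad}Z\le\log\rho(f)-\mathcal B(\theta)/k+C_k$, where $C_k$ depends only on $k$.*

Applied to iterates, part 1 proves Douady's conjecture for all rational maps. For a polynomial of degree $D$ we may take $k=D-1$, and $\rho(f)$ is at most the smallest modulus of a critical point. So part 2 contains the inequality conjectured in [BC2] and restated in [BCR].

**Scope.** Theorem B answers Kapiamba's question for covering maps. I do not prove the uniform statement for truncated maps $f\in\mathcal F^d_\epsilon$ with $\epsilon>0$. Earlier approaches need those maps in order to iterate the operator. Here every level of renormalization is reached directly from $f$: for irrational $\theta$, Theorem B applies at every convergent with $q_{n+1}/q_n\ge N(\epsilon)$, whatever the other partial quotients are. In particular, it gives bounds at all levels for unicritical polynomials and exponential maps of high type, with a single threshold.

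## 2. Three lemmas

Convergence of maps is locally uniform, and includes the statement that they are eventually defined on each compact set. Univalent meromorphic maps normalized at three points form a compact family. This gives the following principle.

**(U)** *If univalent meromorphic maps on a domain, or on an exhaustion of it, converge on a subdisk to a nonconstant map, then they converge on the whole domain to a univalent map.*

**Lemma 1.** *Let $P_n$ be holomorphic maps from open subsets of $\hat{\mathbb C}$ to $\hat{\mathbb C}$, with singular values in finite sets $E_n$. Suppose that $E_n$ converges in the Hausdorff sense to a set $E$ of zero length, and that $P_n$ converges on some disk to a Möbius map $A$. Then $P_n\to A$ off $A^{-1}(E)$.*

*If each $P_n$ is affinely conjugate to an iterate of a map in $\mathcal M_k$, then $A$ is affine and $P_n\to A$ on $\mathbb C$.*

*Proof.* The complement of $E$ is dense and connected. On a disk whose closure misses $E$, all inverse branches of $P_n$ are univalent for large $n$. Consider the points outside $E$ near which some inverse branches converge to $A^{-1}$. They form a nonempty open set, which is relatively closed by (U). This proves the first assertion.

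If $f\in\mathcal M_k$ and $f^m$ is defined on a Jordan curve, then $f^m$ is defined and holomorphic inside it. This follows by induction from the argument principle and the simple connectivity of $\Omega$. Now apply the maximum principle on large circles missing $A^{-1}(E\cup\{\infty\})$. ∎

The next lemma is the source of uniformity in $q$. It is in the spirit of the counting lemma of Benjamini and Schramm [BS].

**Lemma 2.** *Fix $K$. For each $n$, take $N_n\ge1$ disjoint round disks in $\mathbb C$ and a set $E_n$ of at most $KN_n$ points. One can choose one disk $D(z_n,r_n)$ for each $n$ so that every Hausdorff limit of $(E_n-z_n)/r_n$ has zero length.*

*Proof.* Fix $n$, write $E=E_n$, and call the disks $D(z_j,r_j)$. For a dyadic square $Q$, let $N_m(Q)$ count its subsquares $m$ generations down that meet $E$. The number $\nu_t$ of squares of generation $t\in\mathbb Z$ meeting $E$ is nondecreasing in $t$ and at most $|E|$. Hence
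$$\sum_Q(N_m(Q)-1)_+=\sum_t(\nu_{t+m}-\nu_t)\le m|E|.$$

For an integer $a\ge1$, let $\mathcal Q_a(j)$ consist of the dyadic squares with side in $[2^ar_j,2^{a+1}r_j)$ that meet $D(z_j,2^ar_j)$. There are at most nine. Since the disks are disjoint, comparing areas shows that a square belongs to $\mathcal Q_a(j)$ for at most $C4^a$ indices $j$. Therefore
$$\sum_j\ \sum_{a,m\ge1}8^{-a}m^{-3}\sum_{Q\in\mathcal Q_a(j)}(N_m(Q)-1)_+\le C|E|.$$
Choose $j$ whose term is at most $CK$. For all $a$ and $m$, the part of $(E-z_j)/r_j$ in $\mathbb D_{2^a}$ is then covered by $9+CK8^am^3$ squares of side $2^{a+1-m}$. This property passes to limits. Letting $m\to\infty$ gives zero length. ∎

For a fixed finite type map, the following lemma replaces the maximum principle.

**Lemma 3.** *Let $f$ be a finite type map, let $q_n\ge1$, and let $L_n(z)=(z-z_n)/r_n$ with $|z_n|\le1$. Suppose that $L_nf^{q_n}L_n^{-1}\to\mathrm{id}$ off a closed set $E$ of zero length. Then the convergence holds on $\mathbb C$. Moreover, for every disk $\Delta$, the spherical diameters of $f^jL_n^{-1}(\Delta)$, $0\le j\le q_n$, tend to zero uniformly.*

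*Proof.* Since $f$ is open and non-injective, we can fix three disjoint pairs of points, each pair having a common image.

Take any $0\le j_n<q_n$ and put $v_n=f^{j_n}L_n^{-1}$. On a compact subset of $\mathbb C\setminus E$, the map $f\circ v_n$ is eventually injective, so $v_n$ omits a point of each pair. By Montel's theorem $(v_n)$ is normal. A nonconstant limit would be injective, hence Möbius by Painlevé's removability theorem. By Hurwitz's theorem, $f$ would then be injective on a dense open set, which is impossible. So all limits are constant. Taking $j_n=0$ gives $r_n\to0$.

Enlarge $\Delta$ so that $\partial\Delta$ misses $E$. The Jordan curves $\gamma_j=f^jL_n^{-1}(\partial\Delta)$, $0\le j\le q_n$, have uniformly small diameters. Let $\Delta_j$ be the side of $\gamma_j$ lying to its left. Then $\Delta_{q_n}$ is the small side.

Suppose that $\Delta_{j+1}$ is the small side. Its closure lies in a disk $V$ containing at most one singular value. The component of $f^{-1}(V)$ containing $\gamma_j$ is then a topological disk, so it contains one side of $\gamma_j$. As $f$ is injective on $\gamma_j$, it maps this side conformally onto $\Delta_{j+1}$. By orientation this side is $\Delta_j$. It is the small side, because the large side contains one of our pairs.

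By downward induction, all $\Delta_j$ are small and $f^{q_n}:\Delta_0\to\Delta_{q_n}$ is conformal. The maximum principle finishes the proof. ∎

## 3. Charts

By the Schwarz lemma, $u-\alpha$ and $u'$ are $O(e^{-2\pi\operatorname{Im}w})$ on $\mathbb H_{1/2}$, and $|u'|\le10^{-3}$ there. In particular $G$ is injective on $\mathbb H_{1/2}$.

**Lemma 4.** *Let $M\ge10$ be an integer with $|u|\le1/(100M)$ on $\mathbb H_{1/2}$; the value $M=10$ always works. The chart extends to nonvanishing holomorphic maps $\Psi_j$, $|j|\le Mq$, on $\Sigma_M=\{|\operatorname{Re}w|<M,\ \operatorname{Im}w>1\}$. They satisfy $f\circ\Psi_j=\Psi_{j+1}$ and $\Psi_j(w)\sim c\,e(j\theta+w/\ell)$. Moreover, $\Psi_j(w)=\Psi_{j'}(w')$ if and only if*
$$j'=j+aq'-bq,\qquad w'=G^b(w)+a\tag{2}$$
*for some integers $a,b$ with $|b|\le5M$. In particular:*

*(i) If $\Psi_j(w)=\Psi_{j'}(w')$, $|j-j'|<q$ and $|\operatorname{Re}(w-w')|\le0.9$, then $(j,w)=(j',w')$.*

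*(ii) Each $\Psi_j$ is injective on every part of $\Sigma_M$ of width at most $q-0.1$.*

*Proof.* For $|b|\le5M$, the iterate $G^b$ moves points of $\mathbb H_1$ by at most $1/20$. Given $(j,w)$, choose $a$ with $|\operatorname{Re}w+a|\le3/2$, and then $b$ with $0\le j+aq'-bq<q$. Define
$$\Psi_j(w)=\Psi_{j+aq'-bq}(G^b(w)+a).$$
By (a), consecutive choices of $a$ give the same value, and $f\circ\Psi_j=\Psi_{j+1}$. The maps do not vanish, because $\Psi\circ G$ does not. The asymptotics follow from (b) and (1).

By construction, (2) implies equality of the values. Conversely, given equal values, choose the two integers $a$ so that the reduced points have real parts within $3/4$ of each other. Then (c) gives (2).

In (i), relation (2) forces $a=0$ and then $b=0$. In (ii), it gives $aq'=bq$ with $|a|<q$, so again $a=b=0$. ∎

We use the following standard **straightening** twice. Let $h$ be holomorphic and close to $w\mapsto w-1$, and let $\xi^0$ be $C^1$-close to the identity, on a wide rectangle or vertical half-strip. Fix a smooth function $s$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. For $0\le\operatorname{Re}w\le1$ put
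$$\xi(w)=(1-s(\operatorname{Re}w))\,\xi^0(w)+s(\operatorname{Re}w)\,h^{-1}(\xi^0(w-1)),$$
and extend by $h(\xi(w+1))=\xi(w)$. The Beltrami coefficient of $\xi$ is small and $1$-periodic. Extend it by zero to the remaining heights, and let $\tau$ be a solution of the Beltrami equation that commutes with $w\mapsto w+1$. Then $\xi\circ\tau^{-1}$ is holomorphic and satisfies the same functional equation as $\xi$.

**Lemma 5.** *Charts exist. If $q$ is fixed, $\alpha_n\to0$, and $f_n$ converges on a disk about $0$, then there are charts for which, along a subsequence, $\Psi$ converges to a nonconstant map with values in any prescribed neighborhood of $0$.*

*Proof.* Use the coordinate $z=e(\zeta/\ell)$ on $\{|\operatorname{Re}\zeta|<10,\ \operatorname{Im}\zeta>t\}$, with $t$ large. For $0\le j\le q$, the lifts of $f^j$ are $\zeta+(j\theta+\text{integer})\ell$, up to errors exponentially small in $\operatorname{Im}\zeta$. By (1), $f^{q'}$ and $f^q$ have commuting lifts asymptotic to $\zeta-1$ and $\zeta+\alpha$.

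Straighten the first lift with $\xi^0=\mathrm{id}$. The Beltrami coefficient decays exponentially. By the Teichmüller–Wittich–Belinskii theorem, we can normalize so that $\tau-\mathrm{id}$ tends to zero at $i\infty$ and is uniformly small for large $t$. After a vertical shift, this gives $\Psi$ and $G$ satisfying (a) and (b).

An equality $\Psi_j(w)=\Psi_{j'}(w')$ gives $w'-w=a+b\alpha$ up to a small error, for integers with $j-j'=bq-aq'$. If $|j-j'|<q$, then $|b|\le|a|$. So $|\operatorname{Re}(w-w')|\le3/4$ forces $a=b=0$, and local injectivity gives (c).

For a convergent sequence $f_n$, one can use the same $t$ for all large $n$. ∎

Next we assemble the $q$ sectors into a disk. For $m\in\mathbb Z$ put
$$b_m=\lceil mq'/q\rceil,\qquad j_m=b_mq-mq'\in[0,q),\qquad \varepsilon_m=b_{m+1}-b_m\in\{0,1\}.$$
For $0\le x\le1$ and $y>2$, define $\chi$ on the $m$-th *cell* by
$$\chi\big(m+b_m\alpha+x(1+\varepsilon_m\alpha)+iy\big)=\Psi_{j_m}\big(x(1+\varepsilon_mu(iy))+iy\big).$$

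**Lemma 6.** *The map $\chi$ is $\ell$-periodic and is a quasiconformal embedding modulo $\ell$. Its dilatation is $1+O(e^{-2\pi y})$, and $\chi(\zeta)\sim c\,e(\zeta/\ell)$ at the upper end.*

*Let $U$ be its image together with $0$. Then $U$ is simply connected, $f$ is injective on $U$, and $U$ contains no nonzero periodic point of period less than $q$. For an absolute constant $C$,*
$$\log\operatorname{rad}U\ge\log|c|-C/q.\tag{3}$$

*Proof.* At $x=1$, the argument of $\Psi_{j_m}$ is $G^{\varepsilon_m}(iy)+1$. So (2) gives continuity across cells.

Suppose that two points have the same image. Their arguments are related by (2) with $|a|\le1$. If $a=0$, the points agree modulo $\ell$. If $|a|=1$, their cells are adjacent modulo $q$, and the arguments are related by the gluing map $G^{\varepsilon_m}+1$. This map sends $\{\operatorname{Re}w>0\}$ strictly beyond the right edge of the $m$-th region. So both points lie on the common edge and agree.

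The dilatation bound follows from the decay of $u-\alpha$ and $u'$. The asymptotics follow from $j_m\theta\equiv(m+b_m\alpha)/\ell\pmod 1$.

Relation (2) is unchanged when $j$ and $j'$ are both decreased by one. So $f$ is injective on $U$. The assertion on periodic points follows from Lemma 4(i).

Finally, the cylinder $\mathbb C/\ell\mathbb Z$ has circumference $|\ell|$. By the length–area inequality, the image of its part between heights $3$ and $T$ has modulus at least $(T-C)/|\ell|$. The inner boundary is asymptotic to the circle of radius $|c|e^{-2\pi T/|\ell|}$. Letting $T\to\infty$ gives (3). ∎

Since $f$ is injective on $U$, the domain $U$ omits a point from every pair with a common image. By Koebe's theorem and (3), *the sizes of the charts of a given $f$ at a given $p/q$ are bounded*. For $f\in\mathcal M_k$ we also have $\operatorname{rad}U\le4\rho(f)$.

## 4. Charts with definite nonlinearity

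Call a sequence $(f_n,p_n/q_n,\alpha_n)$ *admissible* if $\alpha_n\to0$ and one of the following holds:

* **(I)** All $f_n$ belong to $\mathcal M_k$.
* **(II)** $f_n=f$ is a fixed finite type map, and $q_n\to\infty$.

We pass to subsequences freely and often omit the index $n$.

**Proposition 7.** *Every admissible sequence has a subsequence with charts for which $G_n\to G_\infty\ne\mathrm{id}$.*

*Proof.* Suppose first that $q$ is constant, so that we are in case (I). Rescale so that $\rho(f_n)=1$. Then $f_n\to f_\infty$ on $\mathbb D$. If $f_\infty^q=\mathrm{id}$, Lemma 1 gives $f_n^q\to\mathrm{id}$ on $\mathbb C$, contradicting $\rho(f_n)=1$. So the charts of Lemma 5 work.

Now let $q\to\infty$. Choose charts whose sizes are within a factor $e^{1/q}$ of the supremum. The maps $G_n$ form a normal family. Suppose that $G_n\to\mathrm{id}$. Then Lemma 4 applies with $M=M_n\to\infty$. We construct larger charts.

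**Step 1: a position at which the dynamics converge to translations.**

Let $\Delta=D(2i,1/4)$. The sets $\Psi_j(\Delta)$, $0\le j<q$, are disjoint. In case (II), work in whichever of the coordinates $z$ and $1/z$ puts at least half of the points $\Psi_j(2i)$ in $\overline{\mathbb D}$. Keep only those indices, and discard the index, if there is one, for which $\Psi_j$ has a pole in $\Delta$.

By Koebe's theorem, the round disks with centers $\Psi_j(2i)$ and radii $|\Psi_j'(2i)|/16$ are disjoint. The set $S_q$ has $O(q)$ points. Lemma 2 gives indices $j_n$ and affine rescalings $L_n$ such that $L_n(S_q)$ converges to a set of zero length.

The maps $L_n\Psi_{j_n}$ converge on $\Delta$ to a univalent map. By Lemma 4(ii) and (U), they converge on $\mathbb H_1$ to a univalent map $\psi$. Since $f^q\circ\Psi_j=\Psi_j\circ G_n$, the maps $L_nf^qL_n^{-1}$ tend to the identity on $\psi(\Delta)$. Lemmas 1 and 3 now give
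$$L_nf^qL_n^{-1}\to\mathrm{id}\quad\text{on }\mathbb C.\tag{4}$$

Hence $h_n=L_nf^{q'}L_n^{-1}$ is eventually defined and injective on every disk. It has no pole there. In case (II), this is because the $f^{q'}L_n^{-1}$-image of a large disk is spherically small and meets the $L_n^{-1}$-image of that disk.

By (a) and (U), $h_n$ converges to an affine map $h$ with $h(\psi(w+1))=\psi(w)$. It follows that $\psi$ has no pole, since a pole would be repeated. Koebe's theorem gives $\psi'(w+1)/\psi'(w)\to1$ as $\operatorname{Im}w\to\infty$. So $h$ is a nontrivial translation.

After composing $L_n$ with a fixed affine map, we have $h(w)=w-1$. Then $\psi$ descends under $e$ to a univalent map of a disk fixing $0$. So we may also arrange that $\psi(w)-w\to0$ at $i\infty$. By Koebe's theorems, $\psi^{-1}$ is defined on $\mathbb H_2$ and is within $0.01$ of the identity on $\mathbb H_3$.

**Step 2: extending the chart downwards.**

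Let $\xi^0$ be the identity below height $3$ and $L_n\Psi_{j_n}\psi^{-1}$ above height $4$, interpolated in between by a fixed cutoff. Then $\xi^0\to\mathrm{id}$ in $C^1$ on compact sets.

Straighten $h_n$ using $\xi^0$, on rectangles with top at height $6$ that grow sufficiently slowly downwards and sideways. Above height $4$, the map $\xi^0$ already satisfies the functional equation, so we keep $\xi=\xi^0$ there. The Beltrami coefficient vanishes there and tends to zero uniformly. Normalized by $\tau_n(w)-w\to0$ at $i\infty$, the maps $\tau_n$ tend to the identity on $\mathbb C$, and uniformly on $\mathbb H$.

Put $\Psi^*=L_n^{-1}\circ\xi\circ\tau_n^{-1}$. These holomorphic maps are defined on half-strips that exhaust $\mathbb C$. They satisfy $f^{q'}(\Psi^*(w+1))=\Psi^*(w)$ and
$$L_n\Psi^*\to\mathrm{id}\ \text{ on }\mathbb C,\qquad \Psi^*=\Psi_{j_n}\circ\kappa_n\ \text{ above height }5.\tag{5}$$
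Here $\kappa_n=\psi^{-1}\tau_n^{-1}$ is within $0.02$ of the identity. Also $\Psi^*$ omits $0$ on any fixed half-strip for large $n$, because $h_n$ eventually has no fixed point in a given bounded set.

By (4) and (5), $f^q\circ\Psi^*=\Psi^*\circ G^*$ with $G^*\to\mathrm{id}$, and $G^*=\kappa_n^{-1}G_n\kappa_n$ above height $6$. Thus $G^*-\mathrm{id}$ is $1$-periodic, has limit $\alpha$ at $i\infty$, and tends to zero uniformly on $\mathbb H_{-2}$.

**Step 3: property (c) holds for $\Psi^*$ on $\Sigma-i$, for large $n$.**

Otherwise, along a subsequence, $\Psi^*_j(w)=\Psi^*_{j'}(w')$ violates (c). We may assume that $\operatorname{Im}w'\le\operatorname{Im}w$. Applying $f^{q-j'}$ gives
$$\Psi^*_l(w_1)=\Psi^*(w_2),\qquad 0\le l<q,\qquad (l,w_1)\ne(0,w_2),$$
where $w_1=w+o(1)$ and $w_2=w'+o(1)$. By (5) and Lemma 4(i), no such relation exists if both points are above height $5$ and their real parts differ by at most $0.85$. So $w_2$ is bounded, and we may assume that $w_2\to w_\infty$.

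By (5) and Lemma 4(ii), $\Psi^*$ is eventually injective on $D(w_1,R)$ for each fixed $R$. The same holds for $\Psi_l^*$, since $f^{q-l}\circ\Psi^*_l=\Psi^*\circ G^*$. The functional equation for $f^{q'}$ shows that the maps
$$\zeta\mapsto L_n\Psi^*_l(w_1+\zeta)$$
tend to $w_\infty+\zeta$ at $\zeta=0,-1,-2$. Being univalent on larger and larger disks, they tend to $w_\infty+\zeta$ on all of $\mathbb C$. Therefore
$$\Psi^*_l(w_1+10i)=\Psi^*(w_2+10i+o(1)).$$
Both points are now above height $5$, so $l=0$ and $w_1=w_2+o(1)$. Then (5) gives $w_1=w_2$, a contradiction.

Thus $w\mapsto\Psi^*(w-i)$ is a chart. Its size is
$$|c|\,|e(j_n\theta)|\,|e(-i/\ell)|=|c|\,e^{(2\pi+o(1))/q}.$$
This contradicts the choice of the original charts. ∎

## 5. Counting petals: proof of Theorem A

We adapt Fatou's argument that every attracting petal captures a singular orbit.

Take any charts for an admissible sequence with $G_n\to G_\infty\ne\mathrm{id}$. Let $\nu$ be the index of the first nonzero Fourier coefficient of $G_\infty-\mathrm{id}$. The limit germ $g_\infty$ has $\nu$ attracting petals.

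The inverse Fatou coordinate of a petal lifts to a univalent map $\phi:\{\operatorname{Re}\zeta>0\}\to\mathbb H_2$ with
$$G_\infty(\phi(\zeta))=\phi(\zeta+1),\qquad \phi(\zeta)=\frac{i}{2\pi\nu}\log\zeta+x_0+iy_1+o(1)\quad(\zeta\to\infty).$$
We choose the lift with $|x_0|\le1/2$. By starting far enough inside the petal, we may assume that the image lies in $|\operatorname{Re}w-x_0|<0.3$.

For an integer $R\ge1$, let $D_R=D(2R+1,R)$. For $\zeta$ near its center and $n$ large, $f^{2Rq}$ has the inverse branch
$$\Psi(\phi(\zeta))\mapsto\Psi(G_n^{-2R}(\phi(\zeta))).\tag{6}$$

**Lemma 8.** *After passing to a subsequence, for every sufficiently large $R$ and all $n\ge n(R)$, the branch (6) does not extend univalently to $\Psi(\phi(D_R))$.*

*Proof.* We may assume that $q\ge2$ for all $n$, or that $q=1$ for all $n$.

If $q\ge2$, the maps $\Psi$ are univalent on $\Pi=\{|\operatorname{Re}w-x_0|<0.9,\ \operatorname{Im}w>1\}$. After postcomposition with Möbius maps, they converge there to a univalent map $\psi$.

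If $q=1$, we are in case (I), and $\Psi=\hat\Psi\circ e$ with $\hat\Psi$ univalent on $\mathbb D$. After a linear rescaling of $f_n$, the maps $\hat\Psi$ converge to a univalent map $\hat\psi$. Put $\psi=\hat\psi\circ e$.

Suppose that the lemma fails. Taking limits in (6) and using (U), we find that the germ of $\psi\circ\phi$ at $1$ extends univalently to $D(1,R)$ for arbitrarily large $R$. So $\psi\circ\phi$ is a Möbius map $A$.

If $q=1$, then $f_n$ converges near $0$ to $z\mapsto A(A^{-1}(z)+1)$. This parabolic Möbius map fixes $0$, so it is not affine. That contradicts Lemma 1.

If $q\ge2$, then $\Phi=A^{-1}\circ\psi$ is univalent on $\Pi$ and inverts $\phi$. As $y\to\infty$, the maps $e^{-2\pi\nu y}\Phi(w+iy)$ converge near the line $\operatorname{Re}w=x_0$ to a nonzero multiple of $e(-\nu w)$. By (U), $e(-\nu w)$ is then univalent on a vertical strip of width $1.8$, which is false. ∎

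*Proof of Theorem A.* If the theorem fails, there is an admissible sequence whose $n$-th term has no chart with $\max_{l\le k}|u_l|\ge1/n$. Take the charts of Proposition 7. It suffices to show that $\nu\le k$.

By Lemma 8, there is a fixed $R$ such that, for each petal and large $n$, the set $\Psi(\phi(D_R))$ contains a point $f^m(s)$ with $s\in S$ and $m<2Rq$. In case (I), $s$ is neither $0$ nor $\infty$. If $\nu>k$, two petals use the same $s$ along a subsequence:
$$f^m(s)=\Psi(w),\qquad f^{m'}(s)=\Psi(w'),\qquad m'-m=bq+j,$$
with $0\le b\le2R$ and $0\le j<q$. Then $\Psi_j(G_n^b(w))=\Psi(w')$.

Apply (2) with $M=10$ and let $n\to\infty$. We obtain two points, in different attracting petals, on one orbit of $g_\infty$. This is impossible. ∎

## 6. Proof of Theorem B

### The renormalization

Take a chart from Theorem A with $k=1$. The maps $g$ range in a fixed compact family on which $g''(0)\ne0$. Hence the classical theory of a simple parabolic point applies to $g$ for all small $\alpha$ in the sector, uniformly in $f$ and $p/q$.

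Thus $g$ has a second fixed point $\sigma=O(\alpha)$. The segment $(0,\sigma)$ and its image bound a fundamental crescent, whose quotient is a cylinder. The return map to this cylinder, near the end corresponding to $0$, is the renormalization $\mathcal Rg$.

The crescent lifts to a thin vertical half-strip in $\Sigma$. By (c), its images under $\Psi_0,\dots,\Psi_{q-1}$ are disjoint fundamental crescents for $f^q$, joining $0$ to a cycle of period $q$. By (a),
$$f^{bq+q'}(\Psi(w))=\Psi(G^b(w)-1)$$
along a returning orbit. So $f$ induces the same return map as $g$. This return map is the near-parabolic renormalization of $f$ at $p/q$, as in [K], and we write $\mathcal R_{p/q}f=\mathcal Rg$.

We use the following classical result; see [Sh], or [K, §2] with $q=1$.

> Let $g_n\to g_\infty=z+az^2+\cdots$ with $a\ne0$. Suppose that $g_n(0)=0$ and $g_n'(0)=e(\alpha_n)$, where $\alpha_n\neq0$ and $|\arg\alpha_n|\le\vartheta$. Then $g_n$ has inverse Fatou coordinates $\phi_n^a,\phi_n^r$ converging to the attracting and repelling ones of $g_\infty$. They are related by $\phi_n^r=\phi_n^a\circ\mathcal E_n$. The horn maps $\mathcal E_n$ commute with $\zeta\mapsto\zeta+1$, and are univalent and convergent on a fixed upper half-plane. The map $\mathcal Rg_n$ is induced under $e$ by $\mathcal E_n$ precomposed with a translation.

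Suppose that Theorem B fails along a sequence with $\alpha_n\to0$. We may assume that $g_n\to g_\infty$. Lift $\phi^a_n$ and $\phi^r_n$ compatibly to $\Sigma$, and compose them with $\Psi$. This gives maps $\Xi$ and $\Xi^r$ that semiconjugate $\zeta\mapsto\zeta+1$ to $f^q$.

By Lemma 8, after a convergent translation of the attracting coordinate, there is $m=O(q)$ with
$$\Xi(0)=f^m(v).$$
For some constant $C_0$, the map $\Xi$ is eventually defined on each compact subset of $\{\operatorname{Re}\zeta>-1\}\cup\mathbb H_{C_0}$. By (c), it is eventually univalent on each compact subset of the first half-plane. Likewise, $\Xi^r$ is eventually univalent on each compact subset of a left half-plane.

For a large integer $W$, put
$$Y=\{\tfrac12<\operatorname{Re}\zeta<2W+\tfrac12,\ |\operatorname{Im}\zeta|<W\}.$$
In what follows, $W$ and an integer $b$ are fixed before $n\to\infty$.

### Step 1: the singular orbit in $\Xi(Y)$

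*If $0\le t\le bq$ and $f^t(v)=\Xi(\zeta)$ with $\zeta\in Y$, then $\zeta$ is an integer $l$ and $t=m+lq$.*

Indeed, choose bounded integers $l_1,l_2\ge0$ such that $j=(m+l_1q)-(t+l_2q)$ lies in $[0,q)$. Then $\Xi(l_1)=f^j(\Xi(\zeta+l_2))$. The corresponding points of $\Sigma$ have real parts within $3/4$ of each other. So (c) gives $j=0$ and $\zeta=l_1-l_2$.

### Step 2: the covering structure

For $0\le t\le bq$, define
$$\Xi_{-t}(\zeta)=f^{bq-t}(\Xi(\zeta-b))\qquad\text{on }Y\cap\mathbb H_{C_0+1}.$$
This map does not depend on $b$, and $f^t\circ\Xi_{-t}=\Xi$. Let $V_t$ be the component of $f^{-t}(\Xi(Y))$ containing its image.

Inductively, $V_t$ is simply connected and omits $0$. So $f:V_{t+1}\to V_t$ is either conformal or a cyclic cover branched at $v$. A cyclic cover of infinite order means the universal cover of $V_t\setminus\{v\}$. By Step 1, branching is possible only for $t=m+lq$ with $1\le l\le2W$.

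Also by Step 1, $\Xi_{-m-lq}$ continues univalently to $Y\cap(\mathbb H\cup\{\operatorname{Re}\zeta>l-1\})$. Consider
$$\omega(\zeta)=\Xi_{-m-lq}(l+\zeta),\qquad \omega_1(\zeta)=\Xi_{-m-lq-1}(l+\zeta).$$
These maps are independent of $l$ and $W$ near $i(C_0+2)$, hence also when continued down the imaginary axis. If $\omega(0)\ne v$, put $d=1$. Otherwise let $d$ be the order of branching of $\omega_1$ at $0$.

If $d=1$, induction shows that every map $V_{t+1}\to V_t$ is conformal. Choose $R$ large, and then $W$ so large that $\Xi(Y)\supset\Psi(\phi(D_R))$. The inverse of $f^{2Rq}|V_{2Rq}$ extends (6), as one sees by continuing down the vertical line through the center of $D_R$. This contradicts Lemma 8. Hence $d=d_n\ge2$.

For $bq>m+2Wq$, the map $\Xi^{-1}\circ f^{bq}:V_{bq}\to Y$ is therefore the following tower of covers.

> Start with $Y$ and the identity section over $Y\cap\mathbb H$. For $l=1,\dots,2W$ in turn, take the cyclic cover of order $d$ branched at the limit of the current section at $l$, and lift the section.

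Deck transformations permute the lifts transitively. So the tower, with its section, is unique up to isomorphism.

The same description holds for the model $B_d$. The principal inverse branch of $\Phi_d$ is univalent on $\{\operatorname{Re}\zeta>-1\}\cup\mathbb H$ and sends $0$ to the singular value. Every pullback at that value has order $d$. So for $b>2W$, the principal component of $\Phi_d^{-1}(Y-b)$ is the tower.

This component is simply connected and misses the orbit of $0$. The repelling parametrization is a covering off that orbit. Hence the tower is also isomorphic to $H_d:X\to Y$, where $X$ is the component of $H_d^{-1}(Y)$ selected by the inverse branch of $H_d$ on $\mathbb H$ that fixes $i\infty$.

We obtain a conformal map $\Theta:X\to V_{bq}$ with $f^{bq}\circ\Theta=\Xi\circ H_d$. Since it matches the sections, high on the principal sheet it satisfies
$$\Theta=\Xi^r\circ(\tilde\varphi_n-b),\qquad \tilde\varphi_n:=\mathcal E_n^{-1}\circ H_{d_n}.\tag{7}$$

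### Step 3: returning to the cylinder

Pass to a subsequence on which $d_n$ is constant or tends to infinity. Then $H_{d_n}$ converges. Fix a small disk $\Delta\subset\mathbb H$, so high that it lies on the principal sheet and $\tilde\varphi_n$ converges near $\overline\Delta$.

Let $K\Subset K'\Subset\mathbb H$ be rectangles containing $\Delta$. Choose $W$ with $|H_{d_n}|<W-1$ on $K'$. Then $K'+W\subset X$.

Rescale the dynamical plane affinely so that $\Xi^r(-b)=0$ and $(\Xi^r)'(-b)=1$. For $b$ large and then $n$ large, $\Xi^r$ is univalent on $D(-b,b/2)$. So its image contains $\mathbb D_{b/8}$.

By (7) and Koebe's distortion theorem, $\Theta$ is bounded on $\Delta+W$ independently of large $b$ and $n$. Being univalent on $K'+W$, it is similarly bounded on $K+W$. Fix $b$ so large that this bound is less than $b/8$. Then $(\Xi^r)^{-1}\circ\Theta+b$ extends $\tilde\varphi_n$ univalently to $K+W$.

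The rectangle $K$ is arbitrary, and $\tilde\varphi_n$ commutes with $\zeta\mapsto\zeta+1$. So for every $y>0$, the map $\tilde\varphi_n$ eventually extends to $\mathbb H_y$. By (U), these extensions converge to a univalent map of $\mathbb H$ commuting with $\zeta\mapsto\zeta+1$.

The induced maps $\varphi_n$ therefore converge to a univalent map of $\mathbb D$, and are eventually univalent on $\mathbb D_{1-\epsilon}$. Up to linear precomposition, $\mathcal Rg_n=F_{d_n}\circ\varphi_n^{-1}$. So the conclusion of Theorem B holds for large $n$, a contradiction. ∎

## 7. Proof of Theorem C

As in the work of Buff and Chéritat [BC1] on quadratic polynomials, we add up the losses of conformal radius caused by nearby cycles. Constants now depend only on $k$ if $f\in\mathcal M_k$, and may depend on $f$ in the finite type case. In the latter case we take $\alpha$ so small that $q\ge2$.

**Lemma 9.** *Let $\alpha\ne0$ be real and small, and take a chart from Theorem A. Then $f$ has a cycle $\mathcal C\not\ni0$ of period $q$ with the following property. If $V\ni0$ is a simply connected domain in $\operatorname{Dom}f$ that misses $\mathcal C$, then*
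$$\log\operatorname{rad}V\le\log|c|-\frac1{kq}\log\frac1{|\alpha|}+\frac Cq .$$

*Proof.* The function $\alpha+\sum u_lz^l$ has a zero with $|z|\le C|\alpha|^{1/k}$. To see this, take any convergent sequence of such functions with $\alpha\to0$. The limit vanishes at $0$ to some order $\nu\le k$. The product of the $\nu$ zeros tending to $0$ is therefore $O(\alpha)$.

So $G$ has a fixed point $w_0$ with $0\le\operatorname{Re}w_0<1$, whose height $y_0$ satisfies
$$2\pi y_0\ge\frac1k\log\frac1{|\alpha|}-C .\tag{8}$$
We may assume that $y_0>10$. The points $\Psi_j(w_0)$, $0\le j<q$, form a cycle $\mathcal C$ of exact period $q$. Their preimages under $\chi$ lie within $0.01$ of height $y_0$, with consecutive horizontal gaps within $0.01$ of $1$.

Let $N_T=\{0\}\cup\chi(\overline{\mathbb H_T})$, with $T$ large. Let $\gamma\subset V$ be a rectifiable Jordan curve separating $N_T$ from $\hat{\mathbb C}\setminus V$. Put $\Gamma=\chi^{-1}(\gamma)\subset\mathbb C/\ell\mathbb Z$, and let $J$ be the band $|\operatorname{Im}\zeta-y_0|\le2$.

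Call $x\in\mathbb R/\ell\mathbb Z$ *bad* if $\Gamma$ misses the closed vertical ray above $x+iy_0$. In that case $\chi(x+iy_0)$ lies on the same side of $\gamma$ as $0$, while $\mathcal C$ lies on the other side. So $\Gamma$ meets $D(x+iy_0,1)$.

It follows that $\Gamma$ has length at least $1/4$ in $D(x+iy_0,2)$. Otherwise $\Gamma$ would be a closed curve bounding a disk of diameter less than $1/4$, whose image under $\chi$ contains all of $\hat{\mathbb C}\setminus V$. If $q\ge2$, this contradicts the spacing of $\chi^{-1}(\mathcal C)$. If $q=1$, then $f\in\mathcal M_k$, and it is impossible because both $V$ and $\chi$ omit $\infty$.

Integrating over $x$ shows that the bad set has measure at most $16\operatorname{length}(\Gamma\cap J)$. Hence
$$\ell\le\operatorname{length}(\Gamma\cap\{y_0\le\operatorname{Im}\zeta\le T\})+16\operatorname{length}(\Gamma\cap J).$$
So every such $\Gamma$ has length at least $1$ in the metric
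$$\ell^{-1}\big(\mathbf 1_{\{y_0\le\operatorname{Im}\zeta\le T\}}+16\cdot\mathbf 1_J\big)|d\zeta|.$$
Transport this metric by $\chi$. The dilatation bound of Lemma 6 gives
$$\operatorname{mod}(V\setminus N_T)\le(T-y_0+C)/\ell .$$

As $T\to\infty$, the left side equals $\frac1{2\pi}\log(\operatorname{rad}V/|c|)+T/\ell+o(1)$. Thus
$$\log\operatorname{rad}V\le\log|c|-2\pi(y_0-C)/\ell.$$
Now use (8), the estimate $\ell=q(1+O(\alpha))$, and the boundedness of $|\alpha|\log(1/|\alpha|)$. ∎

*Proof of Theorem C.* Write $\theta=\mu_{p_n/q_n}(\alpha_n)$. Since $|q_n\theta-p_n|<1/q_{n+1}$, relation (1) gives $|\alpha_n|\le2q_n/q_{n+1}$ whenever $q_{n+1}\ge2q_n$.

Fix $N\ge2$ so large that Theorem A and Lemma 9 apply at every index in
$$\mathcal N=\{n:q_{n+1}\ge Nq_n\}.$$
For $n\in\mathcal N$, let $U_n$ and $\mathcal C_n$ be the domain of Lemma 6 and the cycle of Lemma 9.

The cycle $\mathcal C_n$ misses the Siegel disk $Z$. By Lemma 6, it also misses $U_{n'}$ for every $n'>n$ in $\mathcal N$. For $V=Z$ or $V=U_{n'}$, Lemma 9 and (3) give
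$$\log\operatorname{rad}V\le\log\operatorname{rad}U_n-\frac{\log(q_{n+1}/q_n)}{kq_n}+\frac C{q_n}.$$

Let $n_0=\min\mathcal N$. Chain these inequalities along any finite initial segment of $\mathcal N$, taking $V=Z$ at the last step. Since $\sum1/q_n$ is bounded by an absolute constant, we obtain
$$\log\operatorname{rad}Z\le\log\operatorname{rad}U_{n_0}-\frac1k\sum_{n\in\mathcal N}\frac{\log(q_{n+1}/q_n)}{q_n}+C.$$
If $\mathcal N$ is empty, the same inequality holds with $Z$ in place of $U_{n_0}$.

The sum differs from $\mathcal B(\theta)$ by at most $\sum_n q_n^{-1}\log(Nq_n)$, which is bounded in terms of $N$. Since $\operatorname{rad}Z>0$ and $\operatorname{rad}U_{n_0}<\infty$, this proves part 1. For $f\in\mathcal M_k$, both $U_{n_0}$ and $Z$ have conformal radius at most $4\rho(f)$, and part 2 follows. ∎
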